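\documentclass[11pt,twoside]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathcal F}
\newcommand{\XX}{\mathcal X}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}
\newtheorem{Le}[theo]{Lemma}
\newtheorem{Cor}[theo]{Corollary}
\newtheorem{Rem}[theo]{Remark}

\newcommand\qed{\hfill $\square$}

\begin{document}

\title{Classification of global solutions to a supercritical quasilinear Smoluchowski-Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Global solutions to the Smoluchowski-Poisson system with porous medium diffusion in $\RR^n$ are classified in the supercritical range $2n/(n+2)<m<2-2/n$, with no restriction on the symmetry, the mass, or the free energy of the data. Each of them is bounded and splits, for large times, into at most one Lane-Emden steady state and a Barenblatt profile carrying the remaining mass. For $n=3$, finite time blow-up occurs exactly when the free energy becomes negative. Blow-up and complete spreading are then both stable, and every solution at the threshold between them approaches a steady state.
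\end{abstract}

\section{Introduction}\label{i}

This paper describes the behaviour of large solutions to the Smoluchowski-Poisson system
\begin{eqnarray}
\label{sp1}
\partial_t u &=& {\rm div}\left( \nabla u^m - u\,\nabla v \right) \;\;\mbox{in}\;\;(0,\infty)\times\RR^n,\\
\label{sp2}
v &=& K*u \;\;\mbox{in}\;\;(0,\infty)\times\RR^n,\\
\label{sp3}
u(0) &=& u_0\ge 0 \;\;\mbox{in}\;\;\RR^n,
\end{eqnarray}
where $n\ge3$, $K$ is the fundamental solution of $-\Delta$, and
\begin{equation}\label{range}
\frac{2n}{n+2}<m<2-\frac2n\,.
\end{equation}
This is the whole space version of the system studied in \cite{CL,CW08}, with diffusion coefficient $a(z)=mz^{m-1}$. It models an overdamped self-gravitating polytropic gas \cite{ChS} and is also known as the degenerate Keller-Segel system. For $n=3$, condition \eqref{range} reads $6/5<m<4/3$, that is, the polytropic index lies between $3$ and $5$.

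The mass $M=\|u_0\|_1$ is conserved, and the free energy
\begin{equation}\label{F}
\FF:=\frac{P}{m-1}-\frac W2\,,\qquad P:=\int u^m\,dx\,,\qquad W:=\int uv\,dx=\int|\nabla v|^2\,dx\,,
\end{equation}
does not increase with time. The exponent $m=2-2/n$ is critical. Above it solutions are global, at this value blow-up requires a large mass, and below it blow-up occurs for every mass; see \cite{CL,CW08} for a ball and \cite{BCL,Su} for $\RR^n$. In the supercritical case, virial identities give sufficient conditions for blow-up, such as $\FF(u_0)<0$, but do not say what the other solutions do. Small solutions are known to spread like the Barenblatt solution of the porous medium equation \cite{Be,BL,LS}. In the range \eqref{range} there is also, for each $\mu>0$, a compactly supported steady state $U_\mu$ of mass $\mu$ \cite{BL,ChS}, which we call a \emph{star}. The results closest to ours are those of Chen and Wang \cite{ChW} and of Kimijima, Nakagawa, and Ogawa \cite{KNO}. They separate global existence from blow-up when the free energy of $u_0$ lies below a threshold depending on $M$. To our knowledge, the dynamics at higher energies has not been described.

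We remove the restriction on the energy. Theorem~\ref{main} states that every global solution is asymptotically the sum of at most one star and one Barenblatt solution. Theorem~\ref{bu} states that, for $n=3$, the free energy of every non-global solution tends to $-\infty$. In three dimensions the set of initial data thus splits into three parts: an open set of data leading to blow-up, an open set of data which spread completely, and the data leading to a star (Corollary~\ref{cor}).

The scheme is modelled on the theory of the semilinear heat equation. From there we borrow the rescaling argument of \cite{Gi}, the role of a priori bounds in threshold problems \cite{CaL,Qu}, and the idea of decomposing a solution into receding bumps and ruling out more than one by their interaction \cite{BJP,FP}. The rescaling which identifies the Barenblatt profile goes back to \cite{FK}. Two further ingredients are needed here. First, a positive amount of mass may surround the stars as a dilute gas, and its pull could compete with their mutual attraction. We prove that the gas decays at the rate of the porous medium equation, because near a star it can only flow inwards (Lemma~\ref{gas}). Second, Theorem~\ref{bu} rests on a virial inequality whose multiplier dilates space only where the density concentrates (Lemma~\ref{stat}).

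\section{Global solutions}\label{gs}

We fix the exponents
$$
\beta:=\frac1{n(m-1)+2}\,,\qquad d:=n-\frac2{2-m}\,,\qquad \kappa:=\frac{n-2}{m-1}-n\,.
$$
By \eqref{range}, $n\beta>1$, $0<d<(n-2)/2$, and $\kappa>0$. The flux and the dissipation are
$$
J:=u\,\nabla v-\nabla u^m\,,\qquad D:=\int_{\{u>0\}}\frac{|J|^2}{u}\,dx\,.
$$
The scaling
\begin{equation}\label{scal}
u^\ell(t,x):=\ell^{n-d}\,u(\ell^{n-d}t,\ell x)
\end{equation}
preserves \eqref{sp1}-\eqref{sp2}. It multiplies the mass by $\ell^{-d}$, each of $P$, $W$, $\FF$ by $\ell^{n-2-2d}$, and $D$ by $\ell^{2n-2-3d}$. We denote by $\XX$ the cone of non-negative functions in $L^1(\RR^n;(1+|x|^2)dx)\cap L^\infty(\RR^n)$, with the topology of that space. The following four results are quoted from the literature.

\medskip

\noindent\textbf{(A)} \emph{Well-posedness} \cite{BRB,Su}. For $u_0\in\XX$ there is a unique maximal weak solution on an interval $[0,T_{max})$. For $T<T_{max}$ it is non-negative and bounded on $[0,T]\times\RR^n$, with $u\in\mathcal C([0,T];L^1)$ and $u^m\in L^2(0,T;H^1)$. If $T_{max}<\infty$, it is unbounded on $[0,T_{max})\times\RR^n$. The mass is conserved, $\|u(t)\|_\infty\le 2\|u_0\|_\infty$ for $2t\|u_0\|_\infty\le1$, and
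\begin{eqnarray}
\label{diss}
&&\FF(t)+\int_s^tD\,d\tau\le\FF(s)\,,\qquad 0\le s\le t<T_{max}\,,\\
\label{vir}
&&\frac d{dt}\int|x|^2u\,dx=2nP-(n-2)W=2(n-2)\FF-2\kappa P\,.
\end{eqnarray}

\noindent\textbf{(B)} \emph{H\"older estimate} \cite{CHKK,KZ}. Let $w$ be a weak solution to $\partial_tw=\Delta w^m-{\rm div}(wb)$ in $(-1,0]\times B(0,1)$ with $0\le w\le A$ and $|b|\le A$. Then $w$ is H\"older continuous in $[-1/4,0]\times B(0,1/2)$, with exponent and norm depending only on $n$, $m$, and $A$.

\medskip

\noindent\textbf{(C)} \emph{Steady states.} If $0\le U\in L^1\cap L^\infty$, $U^m\in H^1_{loc}$, and $\nabla U^m=U\,\nabla K*U$, then $U$ is radially symmetric and non-increasing about some point \cite{CHVY}. On its positivity set, $U^{m-1}$ then solves a Lane-Emden equation with exponent $1/(m-1)<(n+2)/(n-2)$, whose radial solutions are determined by their central value and vanish at a finite radius; see \cite{BL}. Hence $U=0$, or $U$ is a translate of a star $U_\mu$, and the stars are obtained from one another by \eqref{scal}. In particular, the radius of $U_\mu$ increases with $\mu$, while $\|U_\mu\|_\infty$ and $P(U_\mu)$ are negative powers of $\mu$. By \eqref{vir},
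\begin{equation}\label{poh}
(n-2)\,\FF(U_\mu)=\kappa\,P(U_\mu)\,.
\end{equation}

\noindent\textbf{(D)} \emph{Source solutions} \cite{DK84,DK93}. The only non-negative distributional solution $w\in L^m_{loc}$ to $\partial_tw=\Delta w^m$ in $(0,\infty)\times\RR^n$ with initial trace $\mu\delta_0$ is the Barenblatt solution $Z_\mu(t,x)=t^{-n\beta}Z_\mu(1,t^{-\beta}x)$ of mass $\mu$.

\medskip

With the convention $U_0=Z_0=0$, global solutions are classified as follows.

\begin{theo}\label{main}
Let $n\ge3$, assume \eqref{range}, and let $u_0\in\XX$ have mass $M$. If $T_{max}=\infty$, then $u$ is bounded in $(0,\infty)\times\RR^n$, and there are $M_*\in[0,M]$ and points $x_*(t)\in\RR^n$ with $|x_*(t)|=o(t^{1/n})$ such that
\begin{equation}\label{res}
\lim_{t\to\infty}\left\|u(t)-U_{M_*}(\cdot-x_*(t))-Z_{M-M_*}(t)\right\|_q=0\;\;\mbox{ for all }\;\; q\in[1,\infty]\,.
\end{equation}
\end{theo}

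\begin{Rem}
By \eqref{res}, $\FF(t)\to\FF(U_{M_*})$, so the limit of the free energy determines $M_*$. Since $\FF(U_\mu)$ is decreasing on $(0,\infty)$, a solution whose free energy falls below $\FF(U_M)$ either blows up in finite time or converges to $Z_M$.
\end{Rem}

\noindent\textbf{Proof of Theorem~\ref{main}.}\\
We start with two consequences of a bound on $P$, valid for any solution.

\begin{Le}\label{sub}
Assume that $P\le A$ on $[t_0,t_1]\subset[0,T_{max})$. Then
\begin{itemize}
\item[(i)] $\|u(t_1)\|_\infty\le\max\{2/(t_1-t_0),C(A)\}$;
\item[(ii)] $P(t_1)\le P(t_0)+1/2$ if $t_1-t_0\le\tau$, where $\tau>0$ depends only on $A$ and on an upper bound for $M$.
\end{itemize}
\end{Le}

\noindent\textbf{Proof.} (i) Suppose that $\|u(t_1)\|_\infty>\max\{2/(t_1-t_0),1\}$. Let $t_*$ maximize $(t-t_0)\|u(t)\|_\infty$ over $[t_0,t_1]$ and put $\Lambda:=\|u(t_*)\|_\infty\ge\|u(t_1)\|_\infty$. Then $t_*-t_0\ge2/\Lambda$ and $u\le2\Lambda$ on $[t_*-1/\Lambda,t_*]$. Rescale with $\ell^{n-d}=1/\Lambda$. On a time interval of length one we have $u^\ell\le2$ and $P(u^\ell)\le\ell^{n-2-2d}A\le A$, so that
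$$
\|\nabla K*u^\ell\|_\infty\le C\left(\|u^\ell\|_\infty+\|u^\ell\|_m\right)\le C(A)\,.
$$
At the final time $\|u^\ell\|_\infty=1$, and (B) gives $P(u^\ell)\ge c(A)>0$. Thus $\ell$ is bounded from below and $\Lambda\le C(A)$.

(ii) Write $K=K_1+K_2$ with $K_2:=\min\{K,k\}$. Since $r:=m/(2(m-1))<n/(n-2)$, Young's inequality gives
$$
0\le\int u\,K_1*u\,dx\le\|K_1\|_r\,A^{2/m}\,,
$$
which tends to zero as $k\to\infty$. The kernel $K_2$ is bounded and Lipschitz continuous, so the time derivative of $\int u\,K_2*u\,dx$ is at most $C(k,M)\|J\|_1\le C(k,M)\sqrt{MD}$. Moreover $\int_{t_0}^{t_1}D\,dt\le C(A,M)$ by \eqref{diss}. Choosing first $k$ and then $\tau$, we obtain $W(t_1)-W(t_0)\le1/(m-1)$. The claim follows from $\FF(t_1)\le\FF(t_0)$. \qed

\medskip

From now on $T_{max}=\infty$. The second moment being non-negative, \eqref{diss} and \eqref{vir} show that $\FF$ has a limit $\FF_\infty\ge0$, and that
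\begin{equation}\label{lim}
\int_0^\infty D\,dt<\infty\,,\qquad \liminf_{t\to\infty}P(t)\le P_\infty:=\frac{n-2}{\kappa}\,\FF_\infty\,.
\end{equation}

\begin{Le}\label{prof}
Let $t_k\to\infty$ and assume that $u\le A$ on $[t_k-\tau,t_k]\times\RR^n$, with $A$ and $\tau>0$ independent of $k$. Along a subsequence, there are $N\ge0$, masses $\mu_i\in[\mu_0,M]$ with $\mu_0=\mu_0(A)>0$, and points $y_k^i$ with $|y_k^i-y_k^j|\to\infty$ for $i\ne j$, such that
\begin{equation}\label{dec}
\Big\|u(t_k)-\sum_{i=1}^NU_{\mu_i}(\cdot-y_k^i)\Big\|_\infty\longrightarrow0\,.
\end{equation}
Moreover $P(t_k)\to P_\infty$.
\end{Le}

\noindent\textbf{Proof.} Let $(y_k)$ be any sequence of points. By (B), a subsequence of $u(t_k+\cdot,y_k+\cdot)$ converges locally uniformly in $[-\tau/2,0]\times\RR^n$ to a function $U\le A$ of mass at most $M$. The corresponding translates of $\nabla v$ converge locally uniformly to $\nabla K*U$, because the mass at distance larger than $R$ contributes at most $CMR^{1-n}$. Also $\|J\|_2^2\le AD$, so the fluxes tend to zero in $L^2$ by \eqref{lim}. Therefore $U$ is independent of time and $\nabla U^m=U\nabla K*U$. By (C), $U$ is zero or a translate of a star, and the mass of this star is at least some $\mu_0(A)>0$ since $U\le A$.

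We now extract stars one at a time. If the remainder in \eqref{dec} does not tend to zero, choose $y_k$ where its modulus is at least half its supremum. These points recede from the stars already found, near which the convergence is locally uniform, and they produce a new star. The masses add up to at most $M$, so the process stops.

The remainder is bounded in $L^1$, hence tends to zero in $L^q$ for all $q>1$. By the Hardy-Littlewood-Sobolev inequality, $P(t_k)\to\sum P(U_{\mu_i})$ and $\FF(t_k)\to\sum\FF(U_{\mu_i})$. The last assertion follows from \eqref{poh}. \qed

\medskip

We deduce that $u$ is bounded. Suppose that $P\ge P_\infty+1$ at arbitrarily large times. By \eqref{lim} there are $s_k\to\infty$ with $P(s_k)<P_\infty+1/2$. Let $t_k>s_k$ be the first later time at which $P=P_\infty+1$. Lemma~\ref{sub} shows that $t_k-s_k>\tau$ and that $u$ is bounded on $[t_k-\tau/2,t_k]$ uniformly in $k$. This contradicts the last assertion of Lemma~\ref{prof}. Hence $P$ is bounded, and so is $u$ by Lemma~\ref{sub}(i). By (B), $u$ is uniformly H\"older continuous in $[1,\infty)\times\RR^n$, and Lemma~\ref{prof} applies to every sequence $t_k\to\infty$.

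\medskip

We next follow the stars in time. Choose $R_0$ such that all stars of mass at most $M$ are supported in $B(0,R_0-1)$. Let $0\le\chi\le1$ be smooth, equal to one on $B(0,R_0+3)$ and supported in $B(0,R_0+4)$, and put
$$
G(t,z):=\int(x-z)\,\chi(x-z)\,u(t,x)\,dx\,.
$$
This is a $\mathcal C^1$ function of $(t,z)$. By Lemma~\ref{prof}, at each large time $u(t)$ is uniformly close to a sum of distant stars. If one of them has mass $\mu$ and centre $y$, then $G(t,\cdot)$ is $\mathcal C^1$-close to $z\mapsto\mu(y-z)$ on $B(y,2)$. It thus has exactly one zero in that ball, which is non-degenerate and close to $y$. Since $t\mapsto u(t)$ is continuous in $L^\infty$, the number $N$ of stars is constant for large $t$, and by the implicit function theorem these zeros form $\mathcal C^1$ curves $x_1,\dots,x_N$. We set
$$
\chi_i:=\chi(\cdot-x_i)\,,\quad\mu_i:=\int\chi_iu\,dx\,,\quad\varrho:=\min_i|x-x_i|\,,\quad\delta:=\min_{i\ne j}|x_i-x_j|\,,
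$$
with $\min\emptyset=\infty$. Then $\mu_i\in[\mu_0/2,M]$ and, as $t\to\infty$,
\begin{equation}\label{dec2}
\Big\|u(t)-\sum_{i=1}^NU_{\mu_i(t)}(\cdot-x_i(t))\Big\|_\infty\longrightarrow0\,,\qquad\delta(t)\longrightarrow\infty\,.
\end{equation}
The gas $g$ and its effect on the stars are described by
$$
g:=\Big(1-\sum_i\chi_i\Big)u\,,\qquad\omega(t):=\big\||\nabla K|*g\big\|_\infty\,,\qquad\eps(t):=\int_{\{R_0+3\le\varrho\le R_0+4\}}u\,dx\,.
$$
Both $\omega$ and $\eps$ tend to zero by \eqref{dec2}. Differentiating $G(t,x_i(t))=0$ and using \eqref{sp1} gives
$$
(\mu_iI+O(\eps))\,x_i'=\int\chi_iu\,\nabla v\,dx+O(\eps)\,.
$$
As $\nabla K$ is odd, $\chi_iu$ exerts no force on itself, and the integral on the right equals $\int\chi_iu\,\nabla K*(g+\sum_{j\ne i}\chi_ju)\,dx$. Differentiating $\mu_i$ as well, we find
\begin{equation}\label{ode}
x_i'=\sum_{j\ne i}\mu_j\,\nabla K(x_i-x_j)+O(\delta^{-n}+\omega+\eps)\,,\qquad\mu_i'=O(\eps)\,.
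\end{equation}
In particular $x_i'\to0$. Outside its support, a star attracts like a point mass. So \eqref{dec2} provides $c_0>0$ and $t_0$ such that
\begin{equation}\label{in}
\partial_t\varrho+\nabla v\cdot\nabla\varrho\le-c_0\;\;\mbox{ in }\;\;\{t\ge t_0\,,\;R_0\le\varrho\le R_0+2\}\,.
\end{equation}

To use \eqref{ode} we need rates for $\omega$ and $\eps$. Fix $p>n$ so large that $n\beta(p-1)>p$.

\begin{Le}\label{gas}
There is $\lambda_0\in(0,1)$ with the following property. Let $\lambda\le\lambda_0$, $t_1\ge t_0$, $R\in[R_0,R_0+1]$, and assume that $u\le\lambda$ in $\{t\ge t_1,\ \varrho\ge R\}$. Then, with $h:=\lambda^{(m-1)/2}$, for every $k\ge1$ and $t>t_1$,
$$
\int_{\{\varrho\ge R+h\}}u(t)^p\,dx\le C_k\left[(t-t_1)^{-n\beta(p-1)}+\lambda^k\right],
$$
where $C_k$ does not depend on $\lambda$, $t_1$, or $R$.
\end{Le}

\noindent\textbf{Proof.} For $\nu\ge2$ put
$$
\xi:=\min\{1,((\varrho-R)_+/h)^\nu\}\,,\qquad f:=\xi u\,,\qquad q:=(m+p-1)/2\,.
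$$
We test \eqref{sp1} with $pu^{p-1}\xi^p$. Since $-\Delta v=u$, the drift contributes
$$
p\int u\nabla v\cdot\nabla(u^{p-1}\xi^p)\,dx=(p-1)\int u^{p+1}\xi^p\,dx+\int u^p\,\nabla v\cdot\nabla\xi^p\,dx\,.
$$
By Young's inequality and $\xi^{2q}\le\xi^p$, the diffusion contributes at most
$$
-c\,\|\nabla f^q\|_2^2+C\int u^{2q}\xi^{p-2}|\nabla\xi|^2\,dx\,.
$$
On $S:=\{R<\varrho<R+h\}$ we have $|\nabla\xi|=\nu\xi/(\varrho-R)$. Using \eqref{in}, we see that $y:=\int f^p\,dx$ satisfies
$$
y'+c\,\|\nabla f^q\|_2^2\le p\int f^{p+1}dx+\int_Sf^p\left[\frac{C\nu^2\lambda^{m-1}}{(\varrho-R)^2}+p\lambda-\frac{c_0p\nu}{\varrho-R}\right]dx\,.
$$
If $\lambda_0\le c_0$, the bracket is non-positive unless $\varrho-R\le C\nu h^2$. On that set $\xi\le C_\nu h^\nu$, and the integrand is at most $C_\nu h^{\nu p-4}$. The volume of $S$ is bounded.

Next, by the H\"older and Sobolev inequalities,
$$
\int f^{p+1}dx\le C\,\|f\|_{n(2-m)/2}^{2-m}\,\|\nabla f^q\|_2^2\,.
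$$
Since $n(2-m)/2>1$, $\|f\|_1\le M$, and $f\le\lambda$, this term is absorbed on the left if $\lambda_0$ is small. Finally, interpolating $L^p$ between $L^1$ and $L^{2qn/(n-2)}$ gives $\|\nabla f^q\|_2^2\ge cy^{1+a}$ with $1/a=n\beta(p-1)$. Thus $y'+cy^{1+a}\le C_\nu h^{\nu p-4}$, and therefore
$$
y(t)\le C(t-t_1)^{-1/a}+C_\nu h^{(\nu p-4)/(1+a)}\,.
$$
It remains to take $\nu$ large. \qed

\medskip

We apply this lemma twice. Because $u$ is uniformly H\"older continuous and the stars are far apart, there is $k_0\geq 1$ such that
$$
\sup_{\{\varrho\ge R\}}u(t)\le C\Big(\int_{\{\varrho\ge R\}}u(t)^p\,dx\Big)^{2/k_0}\,,\qquad R\in[R_0,R_0+2]\,,\;\;t\ge t_0\,.
$$
Take $k=k_0$ in Lemma~\ref{gas} and put $\gamma:=n\beta(p-1)/k_0$. For small $\lambda$, we obtain that the bound $u\le\lambda$ in $\{t\ge t_1,\ \varrho\ge R\}$ implies
$$
u\le C\lambda^2\le\lambda/2\;\;\mbox{ in }\;\;\{t\ge t_1+\lambda^{-1/\gamma},\ \varrho\ge R+\lambda^{(m-1)/2}\}\,.
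$$
By \eqref{dec2}, we can start from $R=R_0$ and a value of $\lambda$ so small that $\sum_{j\ge0}(2^{-j}\lambda)^{(m-1)/2}\le1$. Iterating gives $u\le Ct^{-\gamma}$ in $\{\varrho\ge R_0+1\}$ for large $t$.

Now use Lemma~\ref{gas} with $R=R_0+1$, $t_1=t/2$, $\lambda=Ct_1^{-\gamma}$, and $k=k_0$. It yields
\begin{equation}\label{gp}
\|g(t)\|_p+\eps(t)\le C\,t^{-n\beta(p-1)/p}\,.
\end{equation}
Splitting $|\nabla K|$ at radius $t^\beta$, we also get $\omega(t)\le Ct^{-(n-1)\beta}$. By the choice of $p$, and since $n\beta>1$,
\begin{equation}\label{rates}
\int_{t_0}^\infty\eps\,dt<\infty\,,\qquad\omega(t)+\eps(t)=O\big(t^{-(n-1)\beta}\big)=o\big(t^{-(n-1)/n}\big)\,.
\end{equation}
In particular, by \eqref{ode}, each $\mu_i(t)$ has a limit $\mu_i^*>0$.

\begin{Le}\label{one}
We have $N\le1$. If $N=1$, then $|x_1(t)|=o(t^{1/n})$.
\end{Le}

\noindent\textbf{Proof.} Put $f_i:=\sum_{j\ne i}\mu_j^*\nabla K(x_i-x_j)$. By \eqref{ode} and \eqref{rates},
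\begin{equation}\label{nb}
x_i'=f_i+o(\delta^{1-n})+o\big(t^{-(n-1)/n}\big)\,.
\end{equation}
This proves the second assertion. Suppose that $N\ge2$ and let
$$
\Phi:=\sum_{i<j}\mu_i^*\mu_j^*K(x_i-x_j)\,.
$$
Then $\Phi$ is comparable to $\delta^{2-n}$, so that $\Phi\to0$, and $\Phi'=\sum\mu_i^*f_i\cdot x_i'$.

There is $c>0$ such that $\max_i|f_i|\ge c\,\delta^{1-n}$ for every configuration of $N$ distinct points. Otherwise, we could normalize $\delta=1$, place one point of a closest pair at the origin, and pass to the limit, discarding the points which escape to infinity. We would obtain at least two distinct points on which all the forces vanish. This is impossible, since any such configuration satisfies $\sum\mu_i^*f_i\cdot x_i=-(n-2)\Phi<0$.

Fix $a>0$. At a time when $\Phi\ge at^{-(n-2)/n}$ we have $\delta\le C(a)t^{1/n}$, so both errors in \eqref{nb} are $o(\delta^{1-n})$. Hence $\Phi'>0$ at all sufficiently large such times. If there were one such time, the inequality $\Phi\ge at^{-(n-2)/n}$ would persist and $\Phi$ would increase forever, contradicting $\Phi\to0$. As $a$ is arbitrary, $\delta(t)/t^{1/n}\to\infty$. But then \eqref{nb} gives $x_i'=o(t^{-(n-1)/n})$ for every $i$, whence $\delta(t)=o(t^{1/n})$, a contradiction. \qed

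\medskip

If $N=1$ we set $M_*:=\mu_1^*$ and $x_*:=x_1$. If $N=0$ we set $M_*:=0$ and $x_*:=0$. By \eqref{dec2}, $u-g-U_{M_*}(\cdot-x_*)$ tends to zero in $L^1\cap L^\infty$, while $\|g\|_\infty\to0$ and $\|g\|_1\to M-M_*$. Since $\|Z_\mu(t)\|_\infty\to0$, it only remains to show that
\begin{equation}\label{bar}
\|g(t)-Z_{M-M_*}(t)\|_1\longrightarrow0\,.
\end{equation}

Set $g:=0$ for $t<t_0$ and $g_L(t,x):=L^ng(L^{1/\beta}t,Lx)$ for $L\ge1$. By \eqref{gp} and interpolation,
\begin{equation}\label{gL}
\|g_L(t)\|_p\le Ct^{-n\beta(p-1)/p}\,,\qquad\|g_L(t)\|_m^m\le Ct^{2\beta-1}\,.
\end{equation}
Let $\varphi\in\mathcal C^2(\RR^n)$ be bounded together with its derivatives. We test \eqref{sp1} with $(1-\sum\chi_i)\varphi(\cdot/L)$. Since $\int g|\nabla v|\,dx\le M\omega$, we obtain for $t>t_0$
$$
\left|\frac d{dt}\int g\,\varphi(x/L)\,dx-\frac1{L^2}\int g^m\,(\Delta\varphi)(x/L)\,dx\right|\le C_\varphi\left(\frac\omega L+\eps\right).
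$$
Integrate from a large time $t_1$ to $L^{1/\beta}t$. By \eqref{rates}, the term $\omega/L$ contributes $O(L^{1/(n\beta)-1})$. Letting first $L$ and then $t_1$ tend to infinity, we find, for each $t>0$,
\begin{equation}\label{weak}
\lim_{L\to\infty}\left[\int g_L(t)\,\varphi\,dx-\int_0^t\!\!\int g_L^m\,\Delta\varphi\,dx\,ds\right]=(M-M_*)\,\varphi(0)\,.
\end{equation}
Taking for $\varphi$ a smoothed indicator function of $\{|x|>R\}$ and using \eqref{gL}, we see that $g_L(t)$ is tight as $L\to\infty$.

For compactness, we observe that the bound $w\le A$ in (B) can be replaced by $\sup_t\int w\,dx\le A$ when $w$ is continuous on the closed cylinder. Indeed, let $r(t,x):=\min\{1-|x|,\sqrt{1+t}\}$ and let $(t,x)$ maximize $r^nw$. Suppose that $\Lambda:=w(t,x)\ge1$, and put $\ell:=r(t,x)/2$. The function $\Lambda^{-1}w(t+\ell^2\Lambda^{1-m}\,\cdot,x+\ell\,\cdot)$ is bounded by $2^n$ on the unit cylinder and solves the same equation with a drift of smaller size. By (B), $\Lambda\ell^n\le C(A)\int w(t)\,dx$. So $w$ is locally bounded in terms of $A$, and (B) applies.

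Now $|x_*(t)|=o(t^\beta)$. Hence, on a compact subset of $(0,\infty)\times(\RR^n\setminus\{0\})$ and for large $L$, the function $g_L$ solves the equation in (B) with
$$
b=L^{1/\beta-1}\,\nabla v(L^{1/\beta}t,Lx)=O(L^{1/\beta-n})\longrightarrow0\,.
$$
Every sequence $L\to\infty$ therefore has a subsequence along which $g_L$ converges locally uniformly in $(0,\infty)\times(\RR^n\setminus\{0\})$ to some $w$. By tightness and \eqref{gL}, $g_L(t)\to w(t)$ in $L^1\cap L^m$ for each $t>0$. Then \eqref{gL}, \eqref{weak}, and (D) give $w=Z_{M-M_*}$. At $t=1$ this is \eqref{bar}, and Theorem~\ref{main} is proved. \qed

\section{Finite time blow-up in three space dimensions}\label{ftbu}

In this section $n=3$, so that $6/5<m<4/3$ and $0<d<1/2$. The interaction energy at scales larger than $s>0$ is measured by
$$
W_s:=\int\!\!\!\int\frac{u(x)\,u(y)}{s+|x-y|}\,dx\,dy\le\min\left\{4\pi W,\frac{M^2}s\right\}.
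$$
For $1<p<4/3$ we put $\theta_p:=3-2/(2-p)\in(0,1)$, so that $\theta_m=d$. We shall use the following inequality of Hedberg and Adams \cite{Ad,He}, in which $\mathcal M$ is the Hardy-Littlewood maximal operator and $f\ge0$:
\begin{equation}\label{hed}
\int_{B(x,r)}f\,dy\le Qr^{\theta_p}\;\mbox{ for all }\;r>0\quad\Longrightarrow\quad|\nabla K*f(x)|^2\le C\,Q^{2-p}\,\mathcal Mf(x)^p\,.
\end{equation}
It follows from $|\nabla K*f(x)|\le C\int_0^\infty\min\{\mathcal Mf(x),Qr^{\theta_p-3}\}\,dr$.

The next result shows that the virial criterion, applied along the trajectory, detects every blow-up.

\begin{theo}\label{bu}
Let $n=3$, $6/5<m<4/3$, and $u_0\in\XX$. Then $T_{max}<\infty$ if and only if $\FF(t)<0$ for some $t\in[0,T_{max})$. In that case $\FF(t)\to-\infty$ as $t\to T_{max}$.
\end{theo}

\begin{Cor}\label{cor}
Let $n=3$ and $6/5<m<4/3$. Write $\XX$ as the disjoint union of the set $\XX_b$ of data with $T_{max}<\infty$, the set $\XX_0$ of data with $T_{max}=\infty$ and $M_*=0$, and the set $\XX_*$ of data with $T_{max}=\infty$ and $M_*>0$. Then $\XX_b$ and $\XX_0$ are open. Every connected set which meets both of them meets $\XX_*$. In particular, each non-zero $u_0\in\XX$ has a positive multiple in $\XX_*$.
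\end{Cor}

\noindent\textbf{Proof of Theorem~\ref{bu}.}\\
If $\FF(t)<0$ for some $t$, then $T_{max}<\infty$ by \eqref{diss} and \eqref{vir}. The converse relies on a localized virial inequality, in which time plays no role.

\begin{Le}\label{stat}
For each $\vartheta>0$ there is $C=C(m,\vartheta)$ such that, for every $R>0$ and every non-negative $u\in L^1\cap L^\infty$ of mass $M$ with $u^m\in H^1$,
$$
P\le C\left[\FF_++R^{3-d}D+(1+MR^{-d})^\vartheta\,W_R\right].
$$
\end{Le}

\noindent\textbf{Proof.} By \eqref{scal} we may take $R=1$. Let $(\zeta_k)_{k\in\mathbb Z^3}$ be a smooth partition of unity made of translates of one non-negative function, with $\zeta_k$ supported in $B(k,1)$. Set
$$
u_k:=u\,\mathbf 1_{B(k,2)}\,,\qquad v_k:=K*u_k\,,\qquad M_k:=\|u_k\|_1\,,\qquad P_k:=\|u_k\|_m^m\,.
$$
Then $\sum P_k\le CP$ and $\sum M_k^2\le CW_1$. On $B(k,1)$ we have $|\nabla v-\nabla v_k|\le C\psi$ with $\psi:=u*(1+|\cdot|)^{-2}$, and $\|\psi\|_2^2\le CW_1$.

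Let $\eta\in(0,1)$ be small; constants depending on it are written $c_\eta$, $C_\eta$. We construct open sets $O_k$ such that
\begin{equation}\label{good}
\int_{B(k,1)\setminus O_k}|\nabla v_k|^2\,dx\le\eta P_k+C_\eta(1+M)^\vartheta M_k^2\,.
\end{equation}
Since $m>6/5$, we have $\|\nabla v_k\|_2^2\le C\|u_k\|_{6/5}^2\le CP_k^{2/m}$. So \eqref{good} holds with $O_k:=\emptyset$ whenever $P_k\le c_\eta$. Call the remaining indices \emph{active}. They are finite in number and satisfy $M_k\le CP_k^{1/m}\le C_\eta P_k$.

Let $k$ be active and let $p\in(1,m)$. Consider the points $x$ for which
$$
\int_{B(x,r)}u_k\,dy>M_k\,(r/\eta)^{\theta_p}\;\;\mbox{ for some }\;\;r>0\,.
$$
By Vitali's lemma they are covered by balls $B(z_i,5r_i)$ with $\sum(r_i/\eta)^{\theta_p}\le1$. As $\theta_p<1$, this implies $\sum r_i\le\eta$. Let $O_k$ be the union of these balls. With $a:=(p-1)/(m-1)$, inequality \eqref{hed}, the maximal theorem, and the H\"older and Young inequalities give
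$$
\int_{\RR^3\setminus O_k}|\nabla v_k|^2\,dx\le C_\eta M_k^{2-p}\,\|u_k\|_p^p\le C_\eta M_k^{3-p-a}P_k^a\le\eta P_k+C_\eta M_k^{(3-p-a)/(1-a)}\,.
$$
The last exponent lies in $(2,2+\vartheta)$ for $p$ close to $1$, and \eqref{good} follows.

The projection $\Pi_{k,l}$ of $O_k$ on the $l$-th coordinate axis has length at most $10\eta$. Define Lipschitz vector fields by
$$
Y_k(x):=\big(|\Pi_{k,l}\cap(-\infty,x_l)|\big)_{1\le l\le3}\,,\qquad Y:=\sum_k\zeta_kY_k\,.
$$
The matrix $\nabla Y_k$ is diagonal with entries in $[0,1]$, and equals $I$ on $O_k$. Moreover $|Y_k|\le C\eta$, so that $\nabla Y=\sum\zeta_k\nabla Y_k+O(\eta)$.

Let $\sigma:=\frac12|\nabla v|^2I-\nabla v\otimes\nabla v$. Then ${\rm div}\,\sigma=u\nabla v$ and ${\rm tr}\,\sigma=\frac12|\nabla v|^2$. Integrating by parts,
\begin{eqnarray*}
\int J\cdot Y\,dx&=&\int u^m\,{\rm div}\,Y\,dx-\int\sigma:\nabla Y\,dx\\
&\le&(3+C\eta)\,P-\Big(\frac12-C\eta\Big)W+C\sum_k\int_{B(k,1)\setminus O_k}|\nabla v|^2\,dx\,.
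\end{eqnarray*}
By \eqref{good}, the last sum is at most $C\eta P+C_\eta(1+M)^\vartheta W_1$. Since $Y_k=0$ unless $k$ is active,
$$
\Big|\int J\cdot Y\,dx\Big|\le C\Big(D\sum_{k\ {\rm active}}M_k\Big)^{1/2}\le C_\eta(DP)^{1/2}\le\eta P+C_\eta D\,.
$$
Altogether,
$$
(1-C\eta)\,\frac W2\le(3+C\eta)\,P+C_\eta\left[D+(1+M)^\vartheta W_1\right].
$$
We substitute $W/2=P/(m-1)-\FF$. As $1/(m-1)>3$, the lemma follows for $\eta$ small. \qed

\medskip

Suppose now that $T_{max}<\infty$ and that $\FF$ is bounded from below. Then $\FF$ is bounded and $\int_0^{T_{max}}D\,dt<\infty$. We shall reach a contradiction, which proves the theorem since $\FF$ is monotone. Constants may now depend on the solution.

We first show that $W_s$ varies slowly. Put $\phi:=u*(s+|\cdot|)^{-1}$. From
\begin{equation}\label{ball}
\Big(\int_{B(x,r)}u\,dy\Big)^2\le(s+2r)\,W_s
\end{equation}
we get $u*(s+|\cdot|)^{-3}\le Cs^{-5/2}W_s^{1/2}$. The Cauchy-Schwarz inequality then gives $|\nabla\phi|^2\le Cs^{-5/2}W_s^{1/2}\phi$, and so
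$$
\Big|\frac{dW_s}{dt}\Big|=2\,\Big|\int J\cdot\nabla\phi\,dx\Big|\le C\,D^{1/2}s^{-5/4}W_s^{3/4}\,.
$$
Consequently,
\begin{equation}\label{slow}
|W_s^{1/4}(t)-W_s^{1/4}(t')|\le C\;\;\mbox{ whenever }\;\;|t-t'|\le s^{5/2}\,.
\end{equation}

Fix $p\in(6/5,m)$ and put $\alpha:=1-2\theta_p\in(0,1)$. We claim that $s^\alpha W_s(t)$ is unbounded on $\{0<s\le1,\ 0\le t<T_{max}\}$. Otherwise \eqref{ball} with $s=r$ and mass conservation give $\int_{B(x,r)}u\,dy\le Cr^{\theta_p}$ for all $x$, $r$, and $t$. By \eqref{hed},
$$
W\le C\|u\|_p^p\le CP^{(p-1)/(m-1)}\,.
$$
As $p<m$ and $\FF$ is bounded, $P$ is bounded. Then $u$ is bounded by Lemma~\ref{sub}(i), contrary to (A).

For $T<T_{max}$, let $(s,t_1)$ maximize $s^\alpha W_s(t)$ over $(0,1]\times[0,T]$, and put $A:=W_s(t_1)$. By the claim and the bounds $W_s\le\min\{4\pi W,M^2/s\}$, we have $A\to\infty$, $s\to0$, and $t_1\to T_{max}$ as $T\to T_{max}$. On the interval $\mathcal T:=[t_1-s^{5/2},t_1]$, estimate \eqref{slow} gives $W_s\ge A/2$, and therefore
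$$
P=(m-1)\Big(\FF+\frac W2\Big)\ge cA\;\;\mbox{ on }\;\;\mathcal T\,.
$$

Define $R$ by $R^{3-d}=s^{5/2}$. Since $d<1/2$, we have $s<R<1$, and $s/R$ is a positive power of $R$. By maximality, $W_R\le(s/R)^\alpha A$ on $\mathcal T$. If $\vartheta$ is fixed small enough, it follows that $(1+MR^{-d})^\vartheta W_R=o(A)$ uniformly on $\mathcal T$. Lemma~\ref{stat} now yields $s^{5/2}D\ge cA$ almost everywhere on $\mathcal T$, for $T$ close to $T_{max}$. Hence $\int_{\mathcal T}D\,dt\ge cA\to\infty$, which is the desired contradiction. \qed

\medskip

\noindent\textbf{Proof of Corollary~\ref{cor}.}\\
We first check continuous dependence. Let $u_0^k\to u_0$ in $\XX$ and $0<T<T_{max}(u_0)$. Let $T_k$ be the first time at which $P(u^k)$ reaches $1+\sup_{[0,T]}P(u)$, with $T_k:=T$ if this does not happen before $T$. By (A) and Lemma~\ref{sub}, the $u^k$ exist and are uniformly bounded on $[0,T_k]$, and $\inf T_k>0$ for large $k$. By \eqref{diss} and \eqref{vir}, their fluxes are bounded in $L^2$ and their second moments are bounded. Along a subsequence $T_k\to T'$, and (B) and uniqueness give $u^k(T_k)\to u(T')$ in $L^1\cap L^m$. Thus $T_k=T$ for large $k$, and $P$ and $\FF$ at time $T$ depend continuously on the data. By Theorem~\ref{bu}, $\XX_b$ is open.

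Next fix $\bar M>0$ and consider masses $M\le\bar M$. Then $W\le C\|u\|_{6/5}^2\le C(\bar M)P^{1/(3(m-1))}$, and the exponent exceeds one. So there is $\eta\in(0,P(U_{\bar M}))$ such that
$$
P/2\le(m-1)\,\FF\le P\;\;\mbox{ whenever }\;\;P\le\eta\,.
$$
If $P<\eta/2$ at some time, then $P<\eta$ at all later times by \eqref{diss}. The solution is then global by Lemma~\ref{sub}(i), and $M_*=0$ by \eqref{res}, since $P(U_\mu)>\eta$ for $0<\mu\le\bar M$. Conversely, $P\to0$ when $M_*=0$. Among data of mass less than $\bar M$, the set $\XX_0$ is therefore defined by the open condition that $P<\eta/2$ at some time. Hence $\XX_0$ is open.

The statement on connected sets follows. Finally, for $u_0\ne0$ we have $\lambda u_0\in\XX_0$ for small $\lambda>0$, and $\FF(\lambda u_0)<0$ for large $\lambda$ because $m<2$. \qed

\begin{Rem}
The two inequalities in \eqref{range} play different roles. The lower one makes small stars dense and energetic, which gives the compactness in Lemmas~\ref{sub} and~\ref{prof}. The upper one makes the gas spread on the scale $t^\beta$, faster than the scale $t^{1/n}$ on which two stars would collide.
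\end{Rem}

\begin{Rem}
Some questions are left open. Lemma~\ref{stat} uses $n=3$, and we do not know whether Theorem~\ref{bu} holds for $n\ge4$. We have not determined whether $x_*(t)$ converges, nor which values of $M_*\in(0,M)$ are attained. The endpoint $m=2n/(n+2)$ is not covered.
\end{Rem}

\end{document}
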